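\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Zb}{{\mathbb Z}}
\newcommand{\Eb}{{\mathbb E}}
\newcommand{\Pb}{{\mathbb P}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\so}{\mathfrak{s}}
\newcommand{\slower}{\underline{s}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\cost}{cost}

\allowdisplaybreaks

\begin{document}

\title{Sofic dimension is not cost}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We exhibit a sofic probability-measure-preserving equivalence relation whose sofic dimension
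is strictly smaller than its cost. It comes from a Bernoulli action of a uniform lattice in a
right-angled hyperbolic building, and its sofic dimension is one plus the first $\ell^2$-Betti number.
The computation rests on an entropy inequality for random quotients of graphs. The same inequality
shows that a tuple of words takes $d!^{\rho -o(1)}$ values on the symmetric group $S_d$,
where $\rho$ is the rank of its Fox Jacobian, and bounds the probability of every set of values
with an optimal exponent.
\end{abstract}

\maketitle

\section{Introduction}

One can attach a dimension to a system of equations by counting its solutions in a growing family of
finite structures. Over finite fields the exponent in such a count is the dimension of a variety,
and it can be bounded by computing the rank of a Jacobian. When the unknowns are permutations of $d$ points
there is still an exponent, since the number of solutions can be compared with powers of $d!$, and there
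is still a Jacobian, supplied by Fox's free differential calculus. What is missing is an implicit function
theorem to connect the two.

The sofic dimension $s(G)$ of a group $G$ is this exponent for the approximately free approximate solutions
of the relations of $G$. It was introduced by Dykema, Kerr, and Pichot \cite{DKP14} as a discrete counterpart
of free entropy dimension, and independently by Ab\'ert, Bowen, and Nikolov. In \cite{DKP14} it is also defined for
measure-preserving actions and equivalence relations, computed for amenable groups and free groups, and shown
to satisfy a formula for free products amalgamated over amenable subgroups (see also \cite{GP15}).
All of these values agree with those of cost \cite{Gab00}. In \cite{DKP11} the same authors proved that
$s(R)\leq\cost (R)$ for finitely generated ergodic equivalence relations $R$. They observed that equality holds in
every known example and expressed doubt that it holds in general.
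A relation that is not sofic has dimension $-\infty$, so the substance of the problem lies in the sofic case.

For infinite groups the Jacobian predicts the value $1+\beta_1^{(2)} (G)$, which is a lower bound for the cost of
every free action \cite{Gab02}. These two quantities were recently separated by OpenAI, who constructed
a group without fixed price \cite{OAI26}. This does not decide which of them, if either, is the sofic dimension.
As far as we know, every upper bound for sofic dimension obtained so far can be explained by cost: one records
some of the edges of a finite model and recovers the others by closing short cycles.

In this paper we give an upper bound of a different kind, and use it to show that sofic dimension
and cost differ. Consider Bourdon's groups
\[
\Gamma_{N,L} = \langle\, a_i \ (i\in\Zb /N) \mid a_i^L ,\ [a_i ,a_{i+1} ] \,\rangle ,
\]
which for $N\geq 5$ are residually finite uniform lattices in right-angled hyperbolic buildings \cite{Bou97}.
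We prove that if $L$ is large and $\Gamma = \Gamma_{2L^2 ,L}$ then the Bernoulli action on
$\Omega = \{ 0,1\}^\Gamma$ satisfies
\[
s(\Gamma ,\Omega ) = 1 + \beta_1^{(2)} (\Gamma ) = 2L-2
\qquad\text{and}\qquad
\cost (\Gamma ,\Omega ) \geq 2L-2+\tfrac15 .
\]

The main tool, Theorem~\ref{T-quotient}, is established in Section~\ref{S-quotients}. It concerns a random graph
together with a bounded-to-one map onto another graph, and bounds the information that is lost when the map is forgotten.
The idea of the proof is a dichotomy. If one can guess from the first graph which of its edges are identified,
then these edges can be folded together at negligible expense. If one cannot, then every plausible guess
gives a way of resampling the graph, and there are so many of these that the graph must have nearly maximal entropy.
Quotients of this type are familiar from the work of Puder and Parzanchevski on word measures \cite{PP15}, where
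the graphs have bounded size. The dichotomy is reminiscent of the use of spread families in \cite{ALWZ21}, and we organize it
by optimizing an entropy functional, in the spirit of \cite{GGMT25}.

In Section~\ref{S-words} we apply this to a tuple $w = (w_1 ,\dots ,w_r )$ of words in the free group $F_k$ in
which no generator appears more than $L$ times. Let $\rho$ be the least rank of a subgroup of $F_k$ containing the $w_j$, which by
a theorem of Jaikin-Zapirain \cite{Jai24} is the von Neumann rank of the Fox Jacobian of $w$. Corollary~\ref{C-fibers}
says that for uniformly random $\sigma\in S_d^k$ and all $B\subseteq S_d^r$ we have
\[
\Pb (w(\sigma )\in B) \leq d!^{\,o(1)} \bigg( \frac{|B|}{d!^{\,\rho}} \bigg)^{1/L} .
\]
Thus the image of $w$ has $d!^{\rho -o(1)}$ elements and a typical fiber has $d!^{k-\rho +o(1)}$, just as for a morphism of varieties.
The exponent $1/L$ cannot be improved. Earlier estimates in this direction concern a single word, and include the
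fiber bounds of Larsen and Shalev \cite{LS12}, the mixing theorems of Larsen, Shalev, and Tiep \cite{LST19}, and the
small ball estimates of Avni, Glazer, and Larsen for unitary groups \cite{AGL24}.

Section~\ref{S-polygonal} treats complexes of $N$-gons with cyclically typed sides and at most $L$ polygons
on each edge. Theorem~\ref{T-count} bounds their number in terms of the Euler characteristic when $N\geq 2L^2$,
and yields $s(\pi_1 X)\leq 1-\chi (X)$ for every such finite complex $X$.
In Section~\ref{S-lattices} we prove the matching lower bound for Bourdon's groups and obtain, in Theorem~\ref{T-lattice},
\[
s(\Gamma_{N,L} ) = \frac{N(L-1)}{L^2} \qquad (N\geq 2L^2 ).
\]
Finally, in Section~\ref{S-Bernoulli} we estimate the cost of the Bernoulli action and arrive at the
separation, Theorem~\ref{T-main}. Whether $s(G)\leq 1+\beta_1^{(2)} (G)$ holds for all groups remains open.

\section{Random quotients of graphs}\label{S-quotients}

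We write $[d]$ for $\{ 1,\dots ,d\}$ and $H$ for Shannon entropy. A {\it graph} $T = (W,E,\so ,\tau )$ consists of
finite sets $W$ and $E$ of vertices and edges together with source and target maps $\so ,\tau : E\to W$.
We set $\chi (T) = |W|-|E|$. A {\it congruence} $P$ on $T$ consists of an equivalence relation on $W$ and one on $E$
such that equivalent edges have equivalent sources and equivalent targets. It gives rise to a quotient graph $T/P$.
The {\it excess} of $P$ is
\[
\ex (T,P) = \max_{Q\subseteq P} \chi (T/Q) - \chi (T/P) ,
\]
where $Q$ ranges over the congruences contained in $P$.
The {\it partners} of an edge are the other edges in its class. For $F\subseteq E$ we write $[F]$ for the union
of the classes that meet $F$, and we call $F$ {\it saturated} if $F = [F]$.

Fix positive integers $L$ and $M$. We call a congruence {\it bounded} if each class of edges has at most $L$ elements,
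and each class of vertices has at most $M$ elements and contains the sources of at most $M$ edges.

\begin{definition}
An {\it $n$-ensemble} consists of nonrandom sets $W$ and $E$ of cardinality at most $n$, a nonrandom map
$\so :E\to W$, and a random pair $(\tau ,P)$ such that $P$ is a bounded congruence on $T = (W,E,\so ,\tau )$.
Its {\it deficiency} is
\[
D = \Eb |E/P| \log n - H(\tau \mid P) .
\]
\end{definition}

All asymptotic notation in this section refers to $n\to\infty$ and is uniform over ensembles.
We will repeatedly use the following elementary facts. A bounded congruence contains only $e^{O(n)}$ congruences,
and it is determined by its restriction to $W$ up to $e^{O(n)}$ possibilities. If $P$ and the target of
an edge are known, then there are at most $M$ possibilities for the target of each of its partners. In particular
$D\geq -O(n)$. Finally, $W$ has at most $2^n n^{|W|-v}$ partitions into $v$ classes, so that
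\begin{equation}\label{E-partition}
H(P) \leq \Eb \big( |W| - |W/P| \big) \log n + O(n) .
\end{equation}

Our aim is to bound $H(P\mid\tau )$. For $U\subseteq E$ write $\tau_U$ for the restriction of $\tau$ to $U$.
We use $p(\,\cdot \mid \cdot\, )$ for conditional probabilities evaluated at the observed values, and define
the random variables
\begin{align*}
g(U) &= |U|\log n + \log p(\tau_U \mid \tau_{E\setminus U} ) , \\
h(U) &= |U/P|\log n + \log p(\tau_U \mid \tau_{E\setminus U} ,P) .
\end{align*}
The second will only be used when $U$ is saturated. Note that $g$ is a set function depending on $\tau$ alone.
When $U$ is random, $g(U)$ and $h(U)$ denote the values of these set functions at $U$.

If $A$ and $B$ are random quantities that depend on a bounded number of subsets of $E$, we write $A\lesssim B$ to mean that
the maximum of $(A-B)^+$ over all the subsets in question has expectation $O(n)$. By Jensen's inequality,
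$\Eb \max_\alpha Z_\alpha^+ \leq \log (1+\sum_\alpha \Eb e^{Z_\alpha} )$ for any finite family of random variables.
Thus to prove $A\lesssim B$ it is enough to show that $\Eb e^{A-B} \leq e^{O(n)}$ for each fixed choice of the subsets.

\begin{lemma}\label{L-resample}
In every $n$-ensemble the following hold.
\begin{enumerate}
\item $g(U)\leq |U|\log n$.
\item $g(U)\lesssim g(U' )$ for $U\subseteq U'$.
\item $g(U\cup F) - g(U) \lesssim h([F])$ for disjoint $U$ and $F$ such that all partners of edges in $F$ lie in $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is clear. For (2), the random variable
\[
e^{g(U)-g(U')} = n^{-|U' \setminus U|} \big/ p(\tau_{U' \setminus U} \mid \tau_{E\setminus U'} )
\]
has expectation at most $1$.

In the situation of (3) we have $|[F]/P| = |F|$ and $[F]\subseteq U\cup F$. Fix $U$, $F$, and a set $S$, and consider the
event that the hypothesis of (3) holds and $[F]=S$. This event is determined by $P$, and on it
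\[
e^{g(U\cup F) - g(U) - h(S)} = \frac{p(\tau_F \mid \tau_{E\setminus (U\cup F)} )}{p(\tau_S \mid \tau_{E\setminus S} ,P)} .
\]
The conditional expectation of this ratio given $(\tau_{E\setminus S} ,P)$ is the sum of the numerator over the possible
values of $\tau_S$. Each value of $\tau_F$ arises from at most $M^n$ of these, so the sum is at most $M^n$.
\end{proof}

Now fix a real number $K>L$ and associate to each $n$-ensemble the quantity
\[
\Phi = H(P\mid\tau ) - (K-1)D - \Eb \ex (T,P) \log n .
\]
We call an $n$-ensemble {\it extremal} if $\Phi - |E|\sqrt{\log n}$ is within $1$ of its supremum over all $n$-ensembles.
The next two lemmas test extremality against the deletion and the folding of edges.

\begin{lemma}\label{L-delete}
In an extremal ensemble, $Kh(U)\lesssim g(U)$ for saturated $U$.
\end{lemma}

\begin{proof}
Let $U = U(\tau ,P)$ be a saturated set that maximizes $Kh(U)-g(U)$. The maximum is nonnegative, since the empty set is saturated.
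Conditioning on a value of $U$ and deleting the edges in $U$ gives a new $n$-ensemble $(\tau' ,P' )$, with graph $T'$.
Write $D'$ and $\Phi'$ for the averages of $D$ and $\Phi$ over these new ensembles.

By Gibbs' inequality, applied to the probability distribution $(u,t)\mapsto 2^{-|E|} \Pb (\tau_{E\setminus u} = t)$, we have
\[
H(\tau' ,U) \leq H(\tau ) + \Eb \big[ g(U) - |U|\log n\big] + O(n) .
\]
Since $\Pb (U=u ,\ \tau_{E\setminus u} = t \mid P) \leq \Pb (\tau_{E\setminus u} = t \mid P)$, we also have
\[
H(\tau' ,U\mid P) \geq H(\tau \mid P) + \Eb \big[ h(U) - |U/P|\log n\big] .
\]
As $H(\tau' \mid P' ,U) \geq H(\tau' ,U\mid P) - O(n)$, the second inequality gives $D' \leq D - \Eb h(U) + O(n)$.
As $P'$ and $U$ determine $P$ up to $e^{O(n)}$ possibilities, the two together give
\begin{align*}
H(P' \mid \tau' ,U) &\geq H(P) + H(\tau' ,U\mid P) - H(\tau' ,U) - O(n) \\
&\geq H(P\mid\tau ) + \Eb \big[ h(U) - g(U) + (|U| - |U/P|)\log n \big] - O(n) .
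\end{align*}
A congruence contained in $P'$ extends to one contained in $P$ by leaving the edges of $U$ without partners, so that
$\ex (T' ,P' ) \leq \ex (T,P) + |U| - |U/P|$. Altogether,
\[
\Phi' \geq \Phi + \Eb \big[ Kh(U) - g(U)\big] - O(n) .
\]
The number of edges has not increased, and so $\Phi' \leq\Phi +1$ by extremality.
\end{proof}

\begin{lemma}\label{L-fold}
In an extremal ensemble, let $P_1$ and $P_2$ be conditionally independent copies of $P$ given $\tau$. Then the
expected number of edges which have a partner under $P_1 \cap P_2$ is $o(n)$.
\end{lemma}

\begin{proof}
By averaging we can choose, for each value of $\tau$, a bounded congruence $P^* (\tau )$ in such a way that the
expectation in question does not decrease when $P_1 \cap P_2$ is replaced by $Q = P\cap P^* (\tau )$. It is then at most
$2\,\Eb (|E| - |E/Q|)$. Since $Q$ is contained in both $P^* (\tau )$ and $P$, each of $H(Q\mid\tau )$ and $H(Q\mid P)$ is $O(n)$.

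Conditioning on a value of $Q$ and passing to $T/Q$ gives a new $n$-ensemble $(\tau' ,P' )$.
The quotient by $P'$ is still $T/P$, and the excess has not increased. Moreover,
\begin{align*}
H(P' \mid \tau' ,Q) &\geq H(P\mid \tau ,Q) \geq H(P\mid\tau ) - O(n) , \\
H(\tau' \mid P' ,Q) &\geq H(\tau \mid P,Q) - n\log M \geq H(\tau \mid P) - O(n) .
\end{align*}
Thus the average of $\Phi$ over the new ensembles is at least $\Phi - O(n)$. By extremality,
$\Eb (|E| - |E/Q|)\sqrt{\log n} = O(n)$.
\end{proof}

\begin{lemma}\label{L-uniform}
In an extremal ensemble, $H(\tau ) \geq |E|\log n - o(n\log n)$.
\end{lemma}

\begin{proof}
For $\theta >0$ set $A_\theta = \max_{U\subseteq E} (g(U) - \theta |U|\log n)$. Then $A_\theta \geq 0$ and $A_1 = 0$.
We will show that if $\Eb A_\theta = o(n\log n)$ then $\Eb A_{\theta L/K} = o(n\log n)$. This suffices, because $L/K<1$ and
\[
|E|\log n - H(\tau ) = \Eb g(E) \leq \Eb A_\theta + \theta n\log n .
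\]

Let $0<\delta <1$ and choose $m$ such that $(1-\delta^L )^m \leq\delta$. Let $P_1 ,\dots ,P_m$ be conditionally
independent copies of $P$ given $\tau$, and write $h_i$ and $[\,\cdot\, ]_i$ for the set function and the
saturation associated to $(\tau ,P_i )$. Independently of all this, let $U$ contain each edge independently with probability $\delta$.
Let $U_0$ be the union of $U$ and the set of edges $f$ for which there is no $i$ such that all $P_i$-partners of $f$ lie in $U$.
By Lemma~\ref{L-fold}, apart from an expected number $o(n)$ of edges, the $m$ sets of partners of an edge are pairwise disjoint.
In that case the probability that none of them lies in $U$ is at most $(1-\delta^L )^m$. Hence $\Eb |U_0 | \leq 2\delta n + o(n)$.

Given $F\subseteq E$, partition $F\setminus U_0$ into sets $F_1 ,\dots ,F_m$ so that all $P_i$-partners of edges in $F_i$ lie in $U$.
Adjoining these sets to $U_0$ one at a time and using Lemmas~\ref{L-resample} and \ref{L-delete}, we get
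\begin{align*}
g(F) \lesssim g(U_0 \cup F) &\lesssim |U_0 |\log n + \sum_{i=1}^m h_i ([F_i ]_i ) \\
&\lesssim |U_0 |\log n + \frac1K \sum_{i=1}^m g([F_i ]_i ) \\
&\leq |U_0 |\log n + \frac{\theta L}{K} |F| \log n + mA_\theta .
\end{align*}
Therefore $\Eb A_{\theta L/K} \leq (2\delta + o(1))\, n\log n + m\,\Eb A_\theta$. Since $\delta$ was arbitrary, the claim follows.
\end{proof}

\begin{theorem}\label{T-quotient}
Every $n$-ensemble satisfies
\[
H(P\mid\tau ) \leq \Eb \ex (T,P)\log n + (L-1)D + o(n\log n) ,
\]
where the error term depends only on $n$, $L$, and $M$.
\end{theorem}

\begin{proof}
In an extremal ensemble, write $H(P\mid\tau ) = H(P) + H(\tau\mid P) - H(\tau )$. By \eqref{E-partition} and Lemma~\ref{L-uniform},
\[
\Phi \leq \Eb \big[ \chi (T) - \chi (T/P) - \ex (T,P) \big] \log n - KD + o(n\log n) \leq o(n\log n) .
\]
For an arbitrary $n$-ensemble, $\Phi$ is larger than this by at most $n\sqrt{\log n} +1$. This is the desired inequality with
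$K$ in place of $L$. Since $D\leq n\log n$ and $K>L$ was arbitrary, the theorem follows.
\end{proof}

\section{Word maps}\label{S-words}

In this section $w = (w_1 ,\dots ,w_r )$ is a tuple of nontrivial reduced words in the free group $F_k$ on $x_1 ,\dots ,x_k$,
and for each $i$ the letters $x_i^{\pm 1}$ appear at most $L$ times in total. We also write $w$ for the resulting
map $S_d^k \to S_d^r$, with permutations acting on the right. Let $\rho$ be the least rank of a subgroup of $F_k$ that
contains $w_1 ,\dots ,w_r$. We use the theorem of Jaikin-Zapirain that the Fox Jacobian $(\partial w_j /\partial x_i )$
has von Neumann rank $\rho$. In the language of \cite[Thm.\ 1.1, Cor.\ 1.2, Cor.\ 1.5]{Jai24}, the subgroup
$\langle w_1 ,\dots ,w_r \rangle$ has an $L^2$-closure, and this closure is $L^2$-independent and has rank $\rho$.

Let $R$ be a wedge of $r$ circles at a vertex $*$, subdivided, oriented, and labeled so as to spell the words $w_j$.
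For $\sigma\in S_d^k$ let $T_\sigma$ be the graph whose vertices are the pairs $(u,c)$, with $u$ a vertex of $R$ and $c\in [d]$,
and which has an edge from $(u,c)$ to $(v,c\sigma_i )$ for every edge of $R$ from $u$ to $v$ with label $x_i$.
Projection to the second coordinate maps $T_\sigma$ to the Schreier graph of $\sigma$. Let $P_\sigma$ be the congruence
defined by this map.

\begin{lemma}\label{L-Fox}
If every generator appears in $w$, then $\ex (T_\sigma ,P_\sigma ) \leq (k-\rho )d$.
\end{lemma}

\begin{proof}
Let $Q\subseteq P_\sigma$ be a congruence. The $d$ vertices $(*,c)$ remain distinct in $T_\sigma /Q$ and meet every component.
Choose a spanning forest with exactly one of them in each tree. There are $b = d - \chi (T_\sigma /Q)$ edges outside the forest.
They determine $b$ paths between the vertices $(*,c)$ which generate all such paths up to homotopy.

To a path $\gamma$ in the Schreier graph associate its Fox derivative $\partial\gamma$ in the free left $\Zb F_k$-module on the $kd$ edges.
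This is the homotopy invariant defined by $\partial e = e$ for an edge $e$ and
$\partial (\gamma\gamma' ) = \partial\gamma + g\,\partial\gamma'$, where $g$ is the word read along $\gamma$. Let $A$ be the $rd\times kd$
matrix whose rows are the derivatives of the paths that read some $w_j$ starting from some $c$.
By the previous paragraph these rows lie in a submodule with $b$ generators, so $A$ has von Neumann rank at most $b$.

On the other hand, $A$ is obtained from the Fox Jacobian by replacing each $g\in F_k$ with $g\otimes\sigma (g)$. The
unnormalized trace of $g\otimes\sigma (g)$ is $d$ if $g=e$ and $0$ otherwise. The spectral measure of $A^* A$ is therefore $d$
times the corresponding one for the Jacobian, and $A$ has rank $\rho d$. Thus $\chi (T_\sigma /Q) \leq (1-\rho )d$,
while $\chi (T_\sigma /P_\sigma ) = (1-k)d$.
\end{proof}

\begin{theorem}\label{T-words}
Let $\sigma$ be a random element of $S_d^k$ with an arbitrary distribution, and set $\Delta = k\log d! - H(\sigma )$. Then
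\[
H(w(\sigma )) \geq \rho\log d! - L\Delta - o(d\log d) ,
\]
where the error term depends only on $d$ and $w$.
\end{theorem}

\begin{proof}
Discarding generators that do not appear in $w$ leaves $\rho$ unchanged and does not increase $\Delta$, so we may assume that there are none.
For each vertex $u\neq *$ of $R$ take a uniformly random $\pi_u \in S_d$, independently of each other and of $\sigma$,
and let $\pi_*$ be the identity. Rename each vertex $(u,c)$ of $T_\sigma$ as $(u,c\pi_u )$, and name each edge by its image in $R$
and the new name of its source. This turns $(T_\sigma ,P_\sigma )$ into an $n$-ensemble $(\tau ,P)$, where $n/d$ and $M$
are constants depending on $w$.

The congruence $P$ determines and is determined by $(\pi_u )$, while $(\tau ,P)$ determines and is determined by $(\sigma ,(\pi_u ))$.
Hence $H(\tau\mid P) = H(\sigma )$ and $D = \Delta + O(d)$. The map $\tau$ amounts to the permutations $\pi_u^{-1} \sigma_i \pi_v$
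attached to the edges of $R$. Given $\sigma$, these are uniformly distributed subject to their product around the $j$th circle
being $w_j (\sigma )$ for every $j$. Hence $H(P\mid\tau ) \geq H(\sigma\mid\tau ) = H(\sigma\mid w(\sigma ))$.
Theorem~\ref{T-quotient} and Lemma~\ref{L-Fox} now give
\begin{equation}\label{E-fiber}
H(\sigma\mid w(\sigma )) \leq (k-\rho )\log d! + (L-1)\Delta + o(d\log d) ,
\end{equation}
and it remains to subtract this from $H(\sigma ) = k\log d! - \Delta$.
\end{proof}

\begin{corollary}\label{C-fibers}
Let $\sigma\in S_d^k$ be uniformly random. Then, uniformly in $B\subseteq S_d^r$,
\[
\Pb (w(\sigma )\in B) \leq d!^{\,o(1)} \big( |B|/d!^{\,\rho} \big)^{1/L} .
\]
The image of $w$ has $d!^{\rho -o(1)}$ elements, and for each $\eps >0$ the fiber containing $\sigma$
has between $d!^{k-\rho -\eps}$ and $d!^{k-\rho +\eps}$ elements with probability at least $1-d!^{-\eps /L + o(1)}$.
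\end{corollary}

\begin{proof}
For the inequality, apply the theorem to $\sigma$ conditioned on $w(\sigma )\in B$, for which $\Delta = -\log\Pb (w(\sigma )\in B)$.
Taking $B$ to be the image shows that it has at least $d!^{\rho -o(1)}$ elements. It has at most $d!^\rho$,
since the $w_j$ are words in $\rho$ elements of $F_k$. It follows that the fibers which are too small have total probability at most $d!^{-\eps}$.
There are at most $d!^{\rho -\eps}$ fibers which are too large, and to these we apply the inequality.
\end{proof}

\begin{remark}
The word $x_1^L$ has $\rho =1$ and takes the value $e$ with probability $d!^{-1/L + o(1)}$. Thus the exponent in the corollary,
and with it the constant $L-1$ in Theorem~\ref{T-quotient}, is optimal. Note also that every pair of noncommuting words has $\rho =2$.
\end{remark}

The proof of the next corollary is the model for the counting argument in Section~\ref{S-polygonal}.

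\begin{corollary}\label{C-Waring}
Suppose that $\rho =r$, and let $\sigma^1 ,\dots ,\sigma^L \in S_d^k$ be independent and uniformly random. Then
$w(\sigma^1 )\cdots w(\sigma^L )$ takes each value in $S_d^r$ with probability at most $d!^{-r+o(1)}$.
\end{corollary}

\begin{proof}
Condition on the product having a given value. Let $\Delta_j = k\log d! - H(\sigma^j )$ and choose $i$ with $\Delta_i$ minimal.
Since $w(\sigma^i )$ is determined by the $\sigma^j$ with $j\neq i$, inequality \eqref{E-fiber} gives
\begin{align*}
H(\sigma^1 ,\dots ,\sigma^L ) &\leq (Lk-r)\log d! - \sum_{j\neq i} \Delta_j + (L-1)\Delta_i + o(d\log d) \\
&\leq (Lk-r)\log d! + o(d\log d) . \qedhere
\end{align*}
\end{proof}

\section{Polygonal complexes}\label{S-polygonal}

Fix integers $L\geq 2$, $N\geq 5$, and $M\geq 1$.

\begin{definition}\label{D-system}
A {\it system} on a finite set is a family of partitions $\cE_i$ and $\cV_i$ of that set, for $i\in\Zb /N$, such that for every $i$
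\begin{enumerate}
\item $\cE_i$ and $\cE_{i+1}$ refine $\cV_i$,
\item the blocks of $\cE_i$ have at most $L$ elements and those of $\cV_i$ at most $M$,
\item a block of $\cE_i$ and a block of $\cE_{i+1}$ have at most one point in common.
\end{enumerate}
\end{definition}

A system describes a complex of $N$-gons. Its faces are the points, its vertices of type $i$ are the blocks of $\cV_i$, and its
edges of type $i$ are the blocks of $\cE_i$, each of which joins a vertex of type $i-1$ to one of type $i$.
Condition (3) says that two faces never share two consecutive edges. We write $e$ and $v$ for the total numbers of edges and vertices.

A {\it strip} of length $\ell$ on $[d]$ is a sequence $Z = (\cV_0 ,\cE_1 ,\cV_1 ,\dots ,\cE_\ell ,\cV_\ell )$ of partitions
that satisfies the same conditions wherever they make sense. It describes a graph $S_Z$, with $e(Z)$ edges and $v(Z)$ vertices,
which is crossed by $d$ paths of length $\ell$. The vertices of types $1,\dots ,\ell -1$ will be called {\it inner}.
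Let $T_Z$ be the graph obtained by replacing all the partitions other than $\cV_0$ and $\cV_\ell$ with the partition into points,
so that the $d$ paths meet only at their ends. Let $P_Z$ be the congruence on $T_Z$ whose quotient is $S_Z$.

\begin{lemma}\label{L-strip excess}
If $\ell\geq 2L$ then $\ex (T_Z ,P_Z ) = e(Z) - v(Z) + |\cV_0 | + |\cV_\ell | - d$.
\end{lemma}

\begin{proof}
The right side is $\chi (T_Z ) - \chi (S_Z )$, so we must show that $\chi (T_Z /Q) \leq \chi (T_Z )$ for every congruence $Q\subseteq P_Z$.
For a set $A$ of paths let $e_A$ and $v_A$ be the numbers of edges and of inner vertices of $T_Z /Q$ that lie on them.
We prove by induction that $e_A - v_A \geq |A|$. For the set of all $d$ paths this is the desired inequality.

Suppose that some path in $A$ has an edge which lies on no other path in $A$. Removing this path removes at least one edge, and
whenever it removes an inner vertex it removes both edges of the path at that vertex. It therefore lowers $e_A - v_A$ by at least one,
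and the inductive hypothesis applies.

Otherwise each of the $e_A$ edges lies on at least two paths in $A$. These cannot share two consecutive edges, so each of the $v_A$
inner vertices meets at least two of the edges on either side. Thus $4v_A \leq 2e_A$, and
$e_A - v_A \geq e_A /2 \geq \ell |A|/(2L) \geq |A|$.
\end{proof}

\begin{lemma}\label{L-strip}
Let $\ell\geq 2L$ be fixed, and let $Z$ be a random strip of length $\ell$ on $[d]$ in which the number of blocks of each partition is
nonrandom. Set $\Delta = (d + e(Z) - v(Z))\log d - H(Z)$. Then
\[
H(Z\mid\cV_0 ,\cV_\ell ) \leq \big( e(Z) - v(Z) + |\cV_0 | + |\cV_\ell | - d\big) \log d + (L-1)\Delta + o(d\log d) .
\]
\end{lemma}

\begin{proof}
Number the vertices of $T_Z$ of type $1$ by the paths they lie on, and number those of each other type uniformly at random, independently
for the different types. Orient the edges of type $1$ toward type $0$ and all other edges toward type $\ell$, so that every source is an inner vertex.
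Name each edge by its type and the number of its source. This turns $(T_Z ,P_Z )$ into an $n$-ensemble $(\tau ,P)$ with
$n = (\ell +1)d$ and with $2M$ in place of $M$.

The map $\tau$ carries the same information as $\cV_0$, $\cV_\ell$, and the numberings, while $(\tau ,P)$ carries the same information
as $Z$ and the numberings. Hence $H(P\mid\tau ) = H(Z\mid\cV_0 ,\cV_\ell )$ and
\[
H(\tau ,P) = H(Z) + \log \big( |\cV_0 |!\, |\cV_\ell |!\, d!^{\ell -2} \big) = H(Z) + (|W|-d)\log d + O(d) .
\]
Together with \eqref{E-partition} this gives $D\leq\Delta + O(d)$. Now apply Theorem~\ref{T-quotient} and Lemma~\ref{L-strip excess}.
\end{proof}

\begin{theorem}\label{T-count}
Suppose that $N\geq 2L^2$. Then the number of systems on $[d]$ with $e-v\leq t$ is at most $d^{\,t+o(d)}$, uniformly in $t$.
\end{theorem}

\begin{proof}
At the expense of a polynomial factor we may prescribe the number of blocks of every partition. Take a uniformly random
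system with these numbers and cut it into $L$ cyclically consecutive strips $Z_1 ,\dots ,Z_L$, each of length at least $2L$.
Let $I_j$ be the vertex partition shared by $Z_j$ and $Z_{j+1}$, with indices taken modulo $L$. Let $\Delta_j$ be the quantity
associated to $Z_j$ in Lemma~\ref{L-strip}, and index the strips so that $\Delta_L$ is the smallest.

The distribution of $I_j$ is invariant under $S_d$ and its blocks have bounded size, so $H(I_j ) \geq (d - |I_j |)\log d - O(d)$.
The entropy of the system is at most
\[
H(Z_1 ) + \sum_{j=2}^{L-1} \big( H(Z_j ) - H(I_{j-1} )\big) + H(Z_L \mid I_{L-1} ,I_L ) .
\]
By Lemma~\ref{L-strip} this is at most
\[
\sum_{j=1}^L \big( e(Z_j ) - v(Z_j ) + |I_j |\big) \log d - \sum_{j=1}^{L-1} \Delta_j + (L-1)\Delta_L + o(d\log d) .
\]
The first sum equals $(e-v)\log d$, and the terms involving the $\Delta_j$ have nonpositive total.
\end{proof}

We now recall the definition of sofic dimension in a convenient form. Let $G$ be a group with a finite generating family $F$.
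An {\it $(m,\delta )$-model} on $[d]$ is a tuple in $S_d^F$ under which each word of length at most $m$ in $F^{\pm 1}$ fixes at least
$(1-\delta )d$ points if it is trivial in $G$, and at most $\delta d$ points if it is not. By \cite[Thm.\ 2.11 and Sect.\ 3]{DKP14},
\[
s(G) = \inf_{m,\delta} \limsup_{d\to\infty} \frac{1}{d\log d} \log \big| \{ (m,\delta )\text{-models on } [d] \} \big| .
\]
The lower sofic dimension $\slower (G)$ is given by the same formula with a limit infimum.

\begin{corollary}\label{C-complex}
Let $X$ be the complex of a system with $N\geq 2L^2$. Suppose that $X$ is connected and let $G = \pi_1 (X)$. Then
$s(G)\leq 1-\chi (X)$ and $|{\rm Hom}(G,S_d )| \leq d!^{\,1-\chi (X) + o(1)}$.
\end{corollary}

\begin{proof}
Let $r$ be the number of faces of $X$, and generate $G$ by the edges outside a spanning tree. When $m\geq N$, an $(m,\delta )$-model on $[d]$
gives a $d$-fold cover of the $1$-skeleton in which all but $O(\delta d)$ of the lifts of the boundaries of faces are closed.
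Fill in the closed lifts, discard the $O(\delta d)$ cells which lie on none of them, and add isolated polygons to bring the number of faces to $rd$.
Each of the $(rd)!$ numberings of the faces then gives a system on $[rd]$ with $e-v\leq (r-\chi (X) + O(\delta ))d$.

The model and the numbering can be recovered from this system, the list of added polygons, the images of the other faces in $X$,
the discarded cells, and a bijection between $[d]$ and the fiber over one vertex. By Theorem~\ref{T-count} the number of models is thus at most
\[
d^{\,(r-\chi (X) + O(\delta ) + o(1))d} \, d! /(rd)! = d^{\,(1-\chi (X) + O(\delta ) + o(1))d} .
\]
The same count applies to homomorphisms, with $\delta =0$.
\end{proof}

\section{Lattices in right-angled buildings}\label{S-lattices}

Throughout this section $\Gamma = \Gamma_{N,L}$ with $L\geq 2$ and $N\geq 2L^2$. We write $C_i = \langle a_i \rangle$ and
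$V_i = C_i \times C_{i+1}$, and set
\[
\kappa = \frac{N}{L} - \frac{N}{L^2} .
\]
The group $\Gamma$ is the graph product of the $C_i$ over a cycle, and so it is residually finite \cite{HW99}.
The complex whose faces, edges, and vertices are the elements of $\Gamma$, the cosets of the $C_i$, and the cosets of the $V_i$ is
Bourdon's building \cite{Bou97}. It is contractible and its links are complete bipartite graphs $K_{L,L}$.

\begin{lemma}\label{L-Betti}
$1+\beta_1^{(2)} (\Gamma ) = \kappa$.
\end{lemma}

\begin{proof}
The action on the building gives $\beta_2^{(2)} (\Gamma ) - \beta_1^{(2)} (\Gamma ) = 1-\kappa$. A square summable $2$-cycle
is a function in $\ell^2 (\Gamma )$ which sums to zero over every coset of every $C_i$. The groups $C_1 ,C_3 ,\dots ,C_{2L-1}$ generate their
free product, so the incidence graph between elements of $\Gamma$ and cosets of these $L$ groups is an $L$-regular forest. Root one of its trees
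at an element of $\Gamma$. By the Cauchy--Schwarz inequality, the sums of the squared moduli of the function over successive generations of
elements are nondecreasing. The function therefore vanishes at the root, and $\beta_2^{(2)} (\Gamma ) = 0$.
\end{proof}

\begin{lemma}\label{L-upper}
$s(\Gamma )\leq\kappa$.
\end{lemma}

\begin{proof}
Let $(\sigma_i )$ be an $(m,\delta )$-model on $[d]$ for the generators $a_i$, where $m\geq 4L$. Call a point {\it $i$-regular} if
$\sigma_i$ and $\sigma_{i+1}$ define a free action of $V_i$ on its orbit under these two permutations. All but $O(\delta d)$ points are $i$-regular.
Let $\cV_i$ consist of the orbits of the $i$-regular points under $\langle\sigma_i ,\sigma_{i+1} \rangle$, and let $\cE_i$ consist of the
$\sigma_i$-orbits of the points that are both $(i-1)$-regular and $i$-regular. In both cases the remaining points form singletons.

This is a system with $M=L^2$ and $e-v = (\kappa + O(\delta ))d$, and it determines the model up to $e^{O(d)} d^{O(\delta d)}$ possibilities.
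The result follows from Theorem~\ref{T-count}.
\end{proof}

For the reverse inequality we use a cyclic height coordinate to make the relations triangular. This device is used to bound
cost in \cite{PW26} and \cite{OAI26}.

\begin{lemma}\label{L-lower}
If $\Gamma'$ is a subgroup of $\Gamma$ of finite index $q$, then $\slower (\Gamma' ) \geq 1 + q(\kappa -1)$.
\end{lemma}

\begin{proof}
We first treat $\Gamma' = \Gamma$. Let $m$ and $\delta$ be given and let $J$ be a large integer. Take a finite quotient $\bar{\Gamma}$ of $\Gamma$ into
which the ball of radius $m$ and the groups $V_i$ inject. Let $\Gamma$ act on $\Lambda = \bar{\Gamma} \times\Zb /L\times\Zb /J$ as follows. On the first
coordinate it acts by left translation. On the other two, $a_{2j-1}$ for $1\leq j\leq L$ acts by
\[
(c,t)\mapsto \big( c+1 ,\ t + 1_{\{ c+1=j\}} - 1_{\{ c=j\}} \big) ,
\]
and the remaining generators act trivially. This is an action because the displayed map has order $L$ and no two of
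$a_1 ,a_3 ,\dots ,a_{2L-1}$ are consecutive. The orbits of the $C_i$ and the $V_i$ form a system on $\Lambda$ with $e-v = \kappa |\Lambda |$.

Call the last coordinate of a point its height, and let $\Lambda_0$ be the set of points of height $0$. The {\it pivot} of a point $x$ with middle coordinate
$j$ is the edge $C_{2j-1} x$. Distinct points have distinct pivots, and if $x$ has height $t$ then all other points of its pivot have height $t-1$.

Let $n$ be a positive integer. We assign a permutation $\pi (f)\in S_n$ to each edge $f$ in such a way that
\begin{equation}\label{E-faces}
\pi (C_N x)\cdots\pi (C_1 x) = {\rm id} \qquad\text{for all } x\in\Lambda\setminus\Lambda_0 .
\end{equation}
To do so, choose $\pi$ freely on the edges that are not pivots of points in $\Lambda\setminus\Lambda_0$, and then solve the equation for $x$
at the pivot of $x$, taking the heights in the order $J-1,J-2,\dots ,1$. This gives at least $n!^{e-|\Lambda |}$ solutions.
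Choose also arbitrary $b_0 (x)\in S_n$ for $x\in\Lambda$, and set $b_i (x) = \pi (C_i x)b_{i-1} (x)$ for $1\leq i\leq N$.
We obtain at least $n!^e$ distinct families $(b_i (x))$. For each of them define permutations of $\Lambda\times [n]$ by
\[
\sigma_i (x,y) = \big( a_i x,\ b_i (a_i x)^{-1} b_i (x)y\big) = \big( a_i x,\ b_{i-1} (a_i x)^{-1} b_{i-1} (x)y\big) \qquad (1\leq i\leq N).
\]
For $i<N$ the map $(x,y)\mapsto (x,b_i (x)y)$ conjugates $\sigma_i$ and $\sigma_{i+1}$ to $a_i \times {\rm id}$ and $a_{i+1} \times {\rm id}$.
By \eqref{E-faces} the same holds for $\sigma_N$ and $\sigma_1$ over every $V_N$-orbit that misses $\Lambda_0$. Thus the defining relations of $\Gamma$
fail on a proportion at most $L^2 /J$ of the points. Words of length at most $m$ that are nontrivial in $\Gamma$ have no fixed points.
So $(\sigma_i )$ is an $(m,\delta )$-model once $J$ is large.

Given $(\sigma_i )$, each $b_i$ with $0<i<N$ is determined by its value at one point of each $V_i$-orbit. The same is true of $b_0 = b_N$ on the
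$V_N$-orbits that miss $\Lambda_0$, and these leave out at most $L^2 |\Lambda |/J$ points. We thus have at least
\[
n!^{\,e-v-2L^2 |\Lambda |/J} = d^{\,(\kappa - 2L^2 /J - o(1))d}
\]
distinct models on $d = n|\Lambda |$ points. Other values of $d$ are handled by adjoining fewer than $|\Lambda |$ fixed points.
Letting $J\to\infty$ gives $\slower (\Gamma )\geq\kappa$.

For general $\Gamma'$, choose $\bar{\Gamma}$ so that it maps equivariantly onto $\Gamma /\Gamma'$, and let $A\subseteq\Lambda\times [n]$ be the set of $d/q$ points
above the trivial coset. Fix words representing the cosets. Evaluating the associated Schreier generators of $\Gamma'$ on $A$ gives a model for $\Gamma'$, which
is as accurate as we wish if $m$ is large and $\delta$ is small. This model and the restrictions to $A$ of the $q-1$ nontrivial representatives determine
$(\sigma_i )$. Since there are at most $|A|!^{q-1}$ possibilities for these restrictions, $\slower (\Gamma' ) \geq q\kappa - (q-1)$.
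\end{proof}

Lemmas~\ref{L-Betti}, \ref{L-upper}, and \ref{L-lower} together determine the sofic dimension.

\begin{theorem}\label{T-lattice}
Let $L\geq 2$ and $N\geq 2L^2$. Then
\[
s(\Gamma_{N,L} ) = \slower (\Gamma_{N,L} ) = 1 + \beta_1^{(2)} (\Gamma_{N,L} ) = \frac{N(L-1)}{L^2} .
\]
\end{theorem}

By \cite[Prop.\ 3.3]{DKP14}, a subgroup $G'$ of finite index in a group $G$ satisfies $s(G' )-1\leq [G:G' ](s(G)-1)$, and it is asked there
when equality holds. Lemma~\ref{L-lower} shows that it does for these lattices.

\begin{corollary}
Every subgroup $\Gamma'$ of finite index in $\Gamma$ satisfies
\[
s(\Gamma' ) - 1 = \slower (\Gamma' ) - 1 = [\Gamma :\Gamma' ](s(\Gamma ) - 1) .
\]
\end{corollary}

\section{Bernoulli actions}\label{S-Bernoulli}

We keep the notation of the previous section, and now assume that $N = 2L^2$ and that $L$ is large. Thus $\kappa = 2L-2$. Implied constants are absolute.
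Let $(\Omega ,\mu )$ be the free part of the Bernoulli action on $\{ 0,1\}^\Gamma$ with the uniform product measure.
Recall that $\cost (\Gamma ,\Omega )$ is the infimum of the measures of the edge sets of Borel graphs whose components are the orbits \cite{Gab00}.

Let $X$ be the complex whose faces are the points of $\Omega$ and whose edges and vertices of type $i$ are the orbits of $C_i$ and $V_i$.
Each of its components, which we call {\it leaves}, is a copy of the building. A set of edges or vertices of one type is given the measure of its union in $\Omega$ divided
by $L$ or $L^2$, respectively. Thus the edges have total measure $N/L$ and the vertices have total measure $N/L^2$.

The plan is to turn a generating graph into a complex that covers exactly three quarters of the faces of $X$. The first lemma will
force this complex to contain almost all of the $1$-skeleton, so that the absent faces show up in its Euler characteristic.
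It is the only place where we use that the action is Bernoulli.

\begin{lemma}\label{L-expansion}
Let $U\subseteq\Omega$ have measure $1/4$. Then the set of edges of $X$ which have more than $L/3$ of their points in $U$ has measure $O(1/L)$.
\end{lemma}

\begin{proof}
An element $g\in\Gamma$ is the unique element of least syllable length in $C_i g$ unless it has a reduced expression that begins in $C_i$.
The indices $i$ for which the latter happens are pairwise consecutive, so there are at most two of them. Hence every finite set $A\subseteq\Gamma$
meets at least $(N-2)|A|$ of the cosets $C_i g$.

Put $\xi_g (\omega ) = 1_U (g\omega )$. The entropy inequality of Cs\'oka, Harangi, and Vir\'ag \cite{CHV20} converts this expansion into
\begin{equation}\label{E-CHV}
\frac1L \sum_{i} H\big( (\xi_g )_{g\in C_i} \big) \geq (N-2)H(\xi_e ) .
\end{equation}
We recall their argument. By approximation we may assume that $U$ depends on finitely many coordinates. Order the coordinates by independent
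uniform labels, and let $c(g,t)$ be the mutual information of $\xi_g$ and the coordinate $t$ given the earlier coordinates. Then
$H(\xi_e ) = \sum_t c(e,t)$, and the $i$th entropy on the left of \eqref{E-CHV} is at least $\sum_t \max_{g\in C_i} c(g,t)$. For fixed $t$, applying the expansion
to the level sets of $c(\cdot ,t)$ shows that the maxima of this function over all the cosets sum to at least $(N-2)\sum_g c(g,t)$.
Taking expectations and using translation invariance gives \eqref{E-CHV}.

Let $D_i$ be the relative entropy of $(\xi_g )_{g\in C_i}$ with respect to the product of its marginals. By \eqref{E-CHV}, $\sum_i D_i \leq 2L\log 2$.
Let $p_i$ be the probability that $\sum_{g\in C_i} \xi_g > L/3$. Under the product measure this event has probability at most $e^{-2\gamma L}$, where $\gamma = 1/144$.
The variational inequality for relative entropy gives $\gamma Lp_i \leq D_i + \log (1+e^{-\gamma L} )$. The measure in question is therefore
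\[
\frac1L \sum_i p_i \leq \frac{2L\log 2 + Ne^{-\gamma L}}{\gamma L^2} = O(1/L) . \qedhere
\]
\end{proof}

A $2$-complex $Y$ with a combinatorial map to $X$ is {\it folded} if no two edges at a vertex, and no two faces at an edge, have the same image.
In a folded complex an edge lies on at most $L$ faces, and two faces never share two consecutive edges. Every $Y$ has a largest folded quotient,
obtained by Stallings folds \cite{Sta83} and the removal of duplicate faces. Any path in this quotient between the images of two vertices in the same component of $Y$
is homotopic to the image of a path between them. The {\it shadow} of $Y$ is the set of faces of $X$ that have a lift to $Y$.

\begin{lemma}\label{L-closed}
Let $Y$ be a connected folded complex mapping to a leaf of $X$, such that every vertex of type $0$ in the leaf has a lift. Suppose that every path in $Y$
which maps onto $N-4$ consecutive sides of a face $x$ lies on a face above $x$. Then every face of the leaf has a lift.
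\end{lemma}

\begin{proof}
The leaf is a simply connected C(4)--T(4) complex whose pieces are single edges. By Greendlinger's lemma in the form \cite[Thm.\ 9.4]{MW02}, a
nontrivial cyclically reduced loop in it either bounds a face or contains two edge-disjoint subpaths, each consisting of $N-2$ consecutive sides of a face.

We claim that if the images of two vertices $y$ and $y'$ of $Y$ are joined by a reduced path $q$ of length two, then $q$ lifts to a path from $y$ to $y'$.
Let $p$ be the image of a shortest path from $y$ to $y'$. It is reduced because $Y$ is folded. It does not contain $N-4$ consecutive sides of a face,
since by hypothesis these could be replaced in $Y$ by the other four. If $p\neq q$, then the cyclic reduction of $pq^{-1}$ is a nontrivial loop consisting of
a subpath of $p$ and a subpath $q'$ of $q^{-1}$, possibly a single vertex. If this loop bounds a face, then $p$ contains $N-2$ consecutive sides of it.
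Otherwise one of the two subpaths above does not contain $q'$ in its interior, and so it has $N-4$ consecutive sides in $p$. Both cases are impossible,
which proves the claim.

Every vertex of type $i+1$ is the midpoint of a reduced path of length two between vertices of type $i$. By the claim and induction, all vertices of the leaf
have lifts. Given a face, choose lifts of its vertices of even type. By the claim its boundary lifts, and by hypothesis so does the face.
\end{proof}

A {\it measured complex} is a complex $Y$ whose cells form a standard Borel space, with Borel incidence relations and a finite-to-one Borel combinatorial
map to $X$. The measure of a set of cells of $Y$ is the integral over $X$ of the number of its elements in each fiber, and we require the total measure to be finite.
We write $v(Y)$, $e(Y)$, and $f(Y)$ for the measures of the sets of vertices, edges, and faces, and $\chi (Y) = v(Y) - e(Y) + f(Y)$.
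Since the fibers are finite, the largest folded quotient of a measured complex is again a measured complex.

Fix $\eps >0$. Let $B$ be the set of vertices of $X$ of type $0$, which has measure $L^{-2}$. By Gaboriau's induction formula \cite[Prop.\ II.6]{Gab00},
there is a Borel graph $\Psi$ on $B$ whose components are the intersections of $B$ with the leaves and whose edge set has measure less than
\begin{equation}\label{E-graphing}
\cost (\Gamma ,\Omega ) - 1 + L^{-2} + \eps .
\end{equation}
We may assume that the edges of $\Psi$ join vertices at bounded distance in $X$. Indeed, we can delete the edges longer than some large threshold and then add the
pairs of vertices of $B$ that lie on adjacent faces and are no longer connected. The measure of the added pairs tends to zero as the threshold grows.

\begin{definition}
A folded measured complex $Y$ is {\it admissible} if the part of it above each leaf is connected, and it is equipped with
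\begin{enumerate}
\item a Borel choice of one lift of each vertex in $B$, these lifts being called {\it base vertices}, and
\item a Borel family of paths, one for each edge of $\Psi$ and joining the corresponding base vertices, such that every path between base vertices is homotopic in $Y$
to a concatenation of these paths and their inverses.
\end{enumerate}
\end{definition}

There is an admissible complex without faces. To obtain it, subdivide each edge of $\Psi$ so that it maps to a shortest path in $X$, and fold.

\begin{lemma}\label{L-Euler upper}
Every admissible complex satisfies $-\chi (Y) \leq \cost (\Gamma ,\Omega ) - 1 + \eps$.
\end{lemma}

\begin{proof}
At each vertex that is not a base vertex choose, in a Borel way, an edge leading closer to the set of base vertices. These edges form a forest
with one base vertex in each tree. The set $E'$ of remaining edges has measure $e(Y) - v(Y) + L^{-2}$. Project $1$-chains to $E'$.
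Every edge of $E'$ is the projection of a path between base vertices, and hence a finite linear combination of projections of the distinguished paths and
of boundaries of faces. These projections therefore span a dense subspace of $\ell^2 (E' )$ over each leaf. Comparing von Neumann dimensions over the orbit
relation \cite{Gab02}, we see that the measure of $E'$ is at most $f(Y)$ plus the quantity \eqref{E-graphing}.
\end{proof}

We now choose an admissible complex with almost no long unbranched paths on its faces. The minimization below is a variant of the
shortening method of Arzhantseva and Ol'shanskii \cite{AO96}, which was applied to cost, by way of finite models, in \cite{OAI26}.

\begin{lemma}\label{L-minimal}
There is an admissible complex whose shadow has measure $3/4$ and in which each of the following sets has measure at most $\eps$:
\begin{enumerate}
\item the vertices of degree one that are not base vertices,
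\item the faces having five consecutive vertices of degree two, none of them a base vertex.
\end{enumerate}
\end{lemma}

\begin{proof}
For an edge $a$ of a measured complex $Y$ let $m(a)\leq L$ be the number of distinct images in $X$ of the faces at $a$. Let $\Theta (Y)$ be the integral
of the positive function $1-5m(a)/N$ over the edges. Folding does not increase $\Theta$, and for folded complexes $\Theta (Y) = e(Y) - 5f(Y)$.
Take an admissible $Y$ whose shadow has measure at most $3/4$ and for which $\Theta (Y)$ is within $\eps$ of the infimum over all such complexes.

Given a Borel set $A\subseteq\Omega$, we can enlarge $Y$ as follows. For $x\in A$ the preimage of the boundary of $x$ in the $1$-skeleton of $Y$ is a finite
disjoint union of paths and cycles. For each of these that has at least $N-4$ edges and does not bound a face above $x$, attach a new face above $x$ along $N-4$
consecutive edges of it, using four new edges for the other sides. Then fold. The result is admissible. Since $Y$ is folded, none of the edges along which a
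new face is attached was on a face above $x$. Thus each new face contributes $4-5<0$ to the integral, and $\Theta$ has not increased.

Repeat this with $A=\Omega$. The direct limit of the resulting complexes satisfies the hypotheses of Lemma~\ref{L-closed} over every leaf, so the shadows
increase to $\Omega$. At the first step where the measure of the shadow would exceed $3/4$, use instead a smaller set $A$ which makes it exactly $3/4$.
We replace $Y$ by the complex so obtained, for which $\Theta$ is still within $\eps$ of the infimum.

Deleting the vertices in (1) together with their edges preserves admissibility and lowers $\Theta$ by their measure. For each face in (2), we may delete the face,
five such vertices, and the six edges at them. These edges lie on no other face, and paths through them can be rerouted around the rest of the face.
This too preserves admissibility, and it lowers $\Theta$ by the measure of the set of faces involved. Neither operation enlarges the shadow, so both measures are at most $\eps$.
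\end{proof}

\begin{lemma}\label{L-Euler lower}
The complex $Y$ of Lemma~\ref{L-minimal} satisfies
\[
-\chi (Y) \geq \kappa - \tfrac34 - O(1/L) - (N+1)\eps .
\]
\end{lemma}

\begin{proof}
A {\it half-edge} is an edge together with one of its endpoints. Give each half-edge of $Y$ at a vertex $y$ the weight $\frac12 - \frac{1}{\deg y}$.
The total weight is then $e(Y)-v(Y)$, and half-edges at vertices of degree at least three have weight at least $1/6$.

By an {\it arc} of a face we mean a maximal subpath of its boundary that has at least two edges and whose interior vertices have degree two. Its edges lie on no
other face. A face has at most one base vertex, so if it is not among those in Lemma~\ref{L-minimal}(2) then its arcs have at most ten edges and end at vertices
of degree at least three. Redistribute the weight equally among the half-edges of each such arc, so that each receives at least $1/60$.
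On the exceptional faces raise the weights at vertices of degree two to $1/60$, and at vertices of degree one raise them to $0$.
Finally, subtract $m/(2N)\leq 1/(4L)$ from the weight of each half-edge that lies on $m$ faces. The total weight is now at most
\begin{equation}\label{E-total}
-\chi (Y) + (N+1)\eps + L^{-2} .
\end{equation}
All weights are nonnegative, and those with $m\geq 1$ are at least $1/100$. A half-edge at $y$ with $m\geq 2$ has weight exactly
$\frac12 - \frac{1}{\deg y} - \frac{m}{2N}$, and $\deg y>m$ because the $m$ faces continue along distinct edges.

Fix a vertex of $X$, and let $h$ range over its $2L$ half-edges. Write $t(h)$ for the number of faces of the shadow at $h$, and set
\[
u(h) = (\text{total weight of the lifts of } h) + \frac{t(h)}{2N} - \frac12 .
\]
Call $h$ {\it bad} if $t(h)<2L/3$, and let $b$ be the number of bad half-edges. We claim that
\begin{equation}\label{E-local}
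\sum_h u(h) + b \geq -1 .
\end{equation}
Call $h$ {\it simple} if it is not bad and exactly one of its lifts lies on a face. There are three cases.
\begin{enumerate}
\item[(a)] If $h$ is bad, then $u(h)+1\geq 1/2$.
\item[(b)] If $h$ is simple, then the lift in question lies on $t(h)$ faces. Writing $y(h)$ for its vertex, we have $u(h)\geq -1/\deg y(h) \geq -3/(2L)$.
\item[(c)] Otherwise $u(h)\geq 1/200$. This is clear if more than $50$ lifts of $h$ lie on faces. If not, then one lift lies on at least $L/75$ faces and has weight
at least $1/2 - 76/L$, while another has weight at least $1/100$.
\end{enumerate}
If at least $600$ half-edges are not simple, these estimates show that the left side of \eqref{E-local} is nonnegative.
Otherwise each simple half-edge shares a face of the shadow with at least $2L/3 - 600 > L/2$ simple half-edges of the other type.
Two simple half-edges that share a face of the shadow have the same $y(h)$. It follows that all the $y(h)$ coincide. The degree of this vertex is at least
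the number of simple half-edges, so by (b) these contribute at least $-1$ in total. This proves \eqref{E-local}.

Now integrate \eqref{E-local} over the vertices of $X$. The integral of $\sum_h t(h)/(2N)$ is the measure of the shadow, which is $3/4$. The integral of $b$ is $O(1/L)$
by Lemma~\ref{L-expansion}, applied to the complement of the shadow. Hence the total weight is at least
\[
\frac{N}{L^2} (L-1) - \frac34 - O(1/L) ,
\]
and comparison with \eqref{E-total} finishes the proof.
\end{proof}

\begin{theorem}\label{T-main}
For all sufficiently large $L$, the Bernoulli action of $\Gamma = \Gamma_{2L^2 ,L}$ on $\Omega = \{ 0,1\}^\Gamma$ satisfies
\[
s(\Gamma ,\Omega ) = \slower (\Gamma ,\Omega ) = 1 + \beta_1^{(2)} (\Gamma ) = 2L-2
\qquad\text{and}\qquad
\cost (\Gamma ,\Omega ) \geq 2L-2+\tfrac15 .
\]
In particular, its orbit equivalence relation is ergodic and sofic, and has sofic dimension strictly smaller than its cost.
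\end{theorem}

\begin{proof}
By \cite[Thm.\ 5.5]{DKP14}, a Bernoulli action with finite base has the same sofic dimension and lower sofic dimension as the acting group.
The equalities thus follow from Theorem~\ref{T-lattice}. Lemmas~\ref{L-Euler upper} and \ref{L-Euler lower} give
$\cost (\Gamma ,\Omega ) \geq \kappa + \frac14 - O(1/L) - (N+2)\eps$, and $\eps$ was arbitrary.
\end{proof}

In these examples the sofic dimension sides with the Jacobian and not with cost. Our upper bound requires the relations to be cut into $L$ strips,
so that the factor $L-1$ in Theorem~\ref{T-quotient} can be absorbed. It does not apply to the group of \cite{OAI26} or to groups with property (T),
and the following remains open.

\begin{question}
Does every countable group $G$ satisfy $s(G)\leq \beta_1^{(2)} (G) - \beta_0^{(2)} (G) + 1$?
\end{question}

\end{document}
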